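\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ol}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\R}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[Degenerate Hessian equations]
{Second order estimates for degenerate $k$-Hessian equations with general boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for the $k$-Hessian equation with right hand side $f\geq 0$
has a unique $k$-convex solution in $C^{1,1}(\ol\Omega)$ whenever $f^{1/(k-1)}\in C^{1,1}(\ol\Omega)$,
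the domain is uniformly $(k-1)$-convex, and the boundary and the boundary data are of class $C^{3,1}$.
Neither the solution nor the domain is assumed to be convex. This answers a question of
Ivochkina, Trudinger and Wang for every $k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded domain and let $2\leq k\leq n$. We study the regularity up to the
boundary of solutions of
\begin{equation}\label{eq}
\left\{\begin{aligned}
\sigma_k\big(\lambda(D^2u)\big)&=f \;\;\mbox{ in }\Omega,\\
u&=\varphi \;\;\mbox{ on }\partial\Omega,
\end{aligned}\right.
\end{equation}
when the function $f\geq0$ is allowed to vanish. Here $\sigma_k$ is the $k$-th elementary symmetric
polynomial and $\lambda(D^2u)$ is the list of eigenvalues of $D^2u$. Put
\[
\Gamma_k=\{\lambda\in\R^n:\sigma_1(\lambda)>0,\ldots,\sigma_k(\lambda)>0\}.
\]
By a $k$-convex solution we mean a function $u\in C^{1,1}_{\rm loc}(\Omega)\cap C(\ol\Omega)$ which
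takes the boundary values $\varphi$, and for which the equation and the inclusion
$\lambda(D^2u)\in\ol\Gamma_k$ hold almost everywhere. The domain is uniformly $(k-1)$-convex if, for
some $R>0$, the principal curvatures of its boundary satisfy
$(\kappa_1,\ldots,\kappa_{n-1},R)\in\Gamma_k$ at every point.

For smooth data and $f>0$ on $\ol\Omega$, Caffarelli-Nirenberg-Spruck \cite{CNS} proved that
\eqref{eq} has a smooth $k$-convex solution in such a domain; see also Trudinger \cite{T}. In the
degenerate case one looks for solutions in $C^{1,1}(\ol\Omega)$. Krylov \cite{K94,K95} obtained them when
$f^{1/k}\in C^{1,1}(\ol\Omega)$, and Ivochkina-Trudinger-Wang \cite{ITW} gave another proof. For the
Monge-Amp\`ere equation ($k=n$), Guan \cite{Guan} for zero boundary data and Guan-Trudinger-Wang \cite{GTW} in
general showed that the weaker condition
\begin{equation}\label{cond}
f^{1/(k-1)}\in C^{1,1}(\ol\Omega)
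\end{equation}
is enough. The exponent in \eqref{cond} is optimal, by examples of Wang \cite{Wang95} and
Dinew-Pli\'s-Zhang \cite{DPZ}. Ivochkina-Trudinger-Wang \cite[Section 4.2]{ITW} asked whether
\eqref{cond} is also sufficient for $2\leq k\leq n-1$.

Several partial answers are known. Dong \cite{Dong} treated $\varphi\equiv0$. Jiao-Wang \cite{JW} proved
the $C^{1,1}$ estimate with general boundary data for convex solutions in uniformly convex domains.
Lyu \cite{Lyu1} proved it when \eqref{cond} holds in a larger domain, under an a priori lower bound
for $\Delta u$ near the boundary. Recently Lyu \cite{Lyu2} settled the case $k=2$, and proved for
$3\leq k\leq n-1$ that solutions in a ball are uniformly semiconvex. To our knowledge the question
has remained open for all $3\leq k\leq n-1$, even in a ball. Our main result answers it.

\begin{theorem}\label{main}
Let $2\leq k\leq n$. Suppose that $\Omega$ is uniformly $(k-1)$-convex, $\partial\Omega\in C^{3,1}$,
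$\varphi\in C^{3,1}(\partial\Omega)$, and that $f\geq0$ satisfies \eqref{cond}. Then \eqref{eq} has a unique
$k$-convex solution $u$. It belongs to $C^{1,1}(\ol\Omega)$, and
\[
|u|_{C^{1,1}(\ol\Omega)}\leq C,
\]
where $C$ depends only on $n$, $k$, $\Omega$, $|\varphi|_{C^{3,1}(\partial\Omega)}$ and
$|f^{1/(k-1)}|_{C^{1,1}(\ol\Omega)}$.
\end{theorem}

This contains Theorems 1.1 and 1.2 of \cite{JW}. No extension of $f$ beyond $\ol\Omega$ is assumed.
The proof covers $k=2$ and $k=n$ too, and does not use the results of \cite{Lyu2} or \cite{GTW}.
Its first step needs less regularity of the data, and extends the semiconvexity estimates of
\cite{Lyu2} to all $k$ and all uniformly $(k-1)$-convex domains.

\begin{theorem}\label{second}
Let $2\leq k\leq n$. Suppose that $\Omega$ is uniformly $(k-1)$-convex, $\partial\Omega\in C^{2,1}$,
$\varphi\in C^{1,1}(\partial\Omega)$, and that $f\geq0$ satisfies \eqref{cond}. Then \eqref{eq} has a unique
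$k$-convex solution $u$. It is Lipschitz on $\ol\Omega$, and the eigenvalues
$\lambda_1\leq\cdots\leq\lambda_n$ of $D^2u$ satisfy
\[
|\lambda_1|+\cdots+|\lambda_{n-1}|\leq C,\qquad
\lambda_n\leq \frac{C}{\operatorname{dist}(x,\partial\Omega)}
\]
almost everywhere, where $C$ depends only on $n$, $k$, $\Omega$, $|\varphi|_{C^{1,1}(\partial\Omega)}$ and
$|f^{1/(k-1)}|_{C^{1,1}(\ol\Omega)}$.
\end{theorem}

The difficulty in Theorem \ref{main} is the double normal derivative. Following Krylov and \cite{ITW},
we bound it by comparing tangential second derivatives with a barrier. Under \eqref{cond}, the error
produced by differentiating the equation twice can be absorbed by the barrier only where $|D^2u|$ is
not small. This is the reason for the extra hypothesis in \cite{Lyu1}. Our main point is that the
contact with the barrier cannot occur where $|D^2u|$ is small either. At such a point a third
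derivative of $u$ is large, and the strict concavity of $\log\sigma_k$ leads to a contradiction
(Section 7). For this to work we do not estimate each tangential second derivative. We estimate one
weighted sum of them, with the weights given by the linearized operator at the boundary point where
the Hessian is largest. The lower bound needed for this sum is Proposition \ref{pos}.

Some of the tools come from earlier work. Letting the direction of differentiation rotate and dilate
is Krylov's method of quasiderivatives. With it Zhou \cite{Z1,Z2} proved interior estimates like that of
Theorem \ref{second} for Bellman and Hessian equations, in the setting corresponding to
$f^{1/k}\in C^{1,1}$. The use of a large Hessian to compensate for the exponent $1/(k-1)$ is found in
\cite{Guan,Dong,JW}. Bounding the double normal derivative at an extremal boundary point is due to
Trudinger \cite{T}. For $k=2$, Lyu \cite{Lyu2} applied this at a minimum of the tangential trace plus a
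quadratic function, and Proposition \ref{pos} is a weighted counterpart of that step. The case $k=2$ of
\eqref{FA}, and the splitting of third derivatives that we use for $k=2$ in Section 7, also appear in
\cite{Lyu2}.

Section 2 fixes the notation and contains the gradient bound. In Section 3 we estimate tangential second
derivatives throughout the domain. Section 4 gives a maximum principle for the largest eigenvalue, and
Section 5 bounds the mixed derivatives. Sections 6 and 7 deal with the double normal derivative. The two
theorems are deduced by approximation in Section 8.

\section{Notation and $C^1$ estimates}

For symmetric matrices we write $A\cdot B=\tr AB$ and $A(\xi,\zeta)=A\xi\cdot\zeta$. We denote by $|A|$ the
operator norm, by $\lambda_1(A)\leq\cdots\leq\lambda_n(A)$ the eigenvalues, and we put
$\lambda^-(A)=\max\{0,-\lambda_1(A)\}$. We write $\sigma_j(A)$ for $\sigma_j(\lambda(A))$, and
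$A\in\Gamma_k$ for $\lambda(A)\in\Gamma_k$. The vector $\lambda$ with its $i$-th entry deleted is
$(\lambda|i)$, and $(\xi\otimes\zeta)v=(\zeta\cdot v)\xi$.

The following facts are standard \cite{Ga,CNS,LT,Wang09}. The cone $\Gamma_k$, of vectors or of matrices, is
convex and is a connected component of $\{\sigma_k>0\}$. If $\lambda\in\Gamma_k$, then
$(\lambda|i)\in\Gamma_{k-1}$. Hence $A\in\Gamma_k$ has positive trace on every subspace of dimension at least
$n-k+1$. If $A\in\ol\Gamma_2$, then $|A|\leq\sigma_1(A)$. For $A\in\Gamma_k$ put
\[
F=(F^{ij})=\Big(\frac{\partial\log\sigma_k}{\partial A_{ij}}(A)\Big),\qquad
\cF=\tr F=(n-k+1)\frac{\sigma_{k-1}(A)}{\sigma_k(A)}.
\]
Then $F\cdot A=k$. In an eigenbasis of $A$ the matrix $F$ is diagonal, with entries
$F^{ii}=\sigma_{k-1}(\lambda|i)/\sigma_k(\lambda)$, and $F^{11}\geq\cdots\geq F^{nn}>0$. The Newton-Maclaurin
inequalities and an inequality of Lin-Trudinger \cite{LT} give
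\begin{align}
\sigma_{j-1}(A)&\leq C\cF\,\sigma_j(A) &&\mbox{for } 1\leq j\leq k,\label{NM}\\
F^{jj}&\geq c\,\cF &&\mbox{for } 1\leq j\leq n-k+1.\label{LT}
\end{align}
By G{\aa}rding's inequality, every symmetric matrix $\widetilde F$ with the same eigenvalues as $F$ satisfies
\begin{equation}\label{Gar}
\widetilde F\cdot X\geq k\big(\sigma_k(X)/\sigma_k(A)\big)^{1/k}\geq0\quad\mbox{for all } X\in\ol\Gamma_k .
\end{equation}
Finally, $\sigma_k$ is hyperbolic with respect to $A$ \cite{Ga}. That is, for every symmetric $B$ there are real
numbers $\mu_1\leq\cdots\leq\mu_k$ with $\sigma_k(A+tB)=\sigma_k(A)\prod_j(1+t\mu_j)$, and then
$B-\mu_1A\in\ol\Gamma_k$. We have $F\cdot B=\sum\mu_j$, and
\[
\|B\|^2:=\sum_j\mu_j^2=-\frac{d^2}{dt^2}\Big|_{t=0}\log\sigma_k(A+tB)
\]
is a nonnegative quadratic form in $B$, depending on $A$. It follows that
\begin{equation}\label{Dikin}
(F\cdot B)^2\leq k\|B\|^2,\qquad \|B\|A\pm B\in\ol\Gamma_k .
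\end{equation}

In Sections 2--7 all data are smooth. We assume that $\Omega=\{\psi>0\}$, where
\begin{equation}\label{psi}
|\psi|+|D\psi|\geq c_0>0\ \mbox{ in }\R^n,\qquad -D^2\psi-I\in\ol\Gamma_k\ \mbox{ on }\ol\Omega,
\end{equation}
that $\varphi$ is defined on $\R^n$, and that $f=g^{k-1}$ with $g>0$ on $\ol\Omega$. The function
$u\in C^\infty(\ol\Omega)$ is the $k$-convex solution of \eqref{eq}. The letters $C,c$ denote positive constants
that depend only on $n$, $k$, $c_0$, $\operatorname{diam}\Omega$, $|\psi|_{C^4}$, $|\varphi|_{C^4}$ and
$|g|_{C^2(\ol\Omega)}$. In Sections 2 and 3 only the norms $|\psi|_{C^3}$ and $|\varphi|_{C^2}$ of $\psi$ and
$\varphi$ are used.

Unless stated otherwise, $A=D^2u$ and $L=F^{ij}\partial_{ij}$. By \eqref{Gar}, \eqref{psi} and the differentiated
equation,
\begin{equation}\label{Lpsi}
L\psi\leq-\cF,\qquad |Lu_i|=|(\log f)_i|\leq C/g .
\end{equation}
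From \eqref{NM} we obtain
\begin{equation}\label{gF}
|A|\leq\sigma_1(A)\leq C(g\cF)^{k-1},\qquad \sigma_2(A)\leq Cg\,(g\cF)^{k-2}.
\end{equation}
In particular,
\begin{equation}\label{big}
1/g\leq C\cF\quad\mbox{wherever } |A|\geq1 .
\end{equation}

The next estimate is known \cite[Section 2]{JW}. We include the short proof.

\begin{proposition}\label{C1}
We have $|u-\varphi|\leq C\psi$ and $|Du|\leq C$ in $\Omega$. Moreover $|u_{\tau\tau}|\leq C$ on $\partial\Omega$
for all unit tangent vectors $\tau$.
\end{proposition}

\begin{proof}
For large $N$, the function $\varphi-N\psi$ is a $k$-convex subsolution and $\varphi+N\psi$ is superharmonic. This
gives the first estimate, and a bound for $|Du|$ on $\partial\Omega$. The bound for $u_{\tau\tau}$ follows by
differentiating the boundary condition twice. Now fix a unit vector $\xi$ and a point $x_*$ at distance $1$ from
$\Omega$. At an interior maximum of $u_\xi+N|x-x_*|^2$ we would have $|A|\geq2N$. Then
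$0\geq 2N\cF-C/g\geq(2N-C)\cF$ by \eqref{big}, which is false for large $N$.
\end{proof}

We also need a version of Glaeser's inequality up to the boundary; compare \cite{Bl}.

\begin{lemma}\label{glaeser}
The function $\sqrt g$ has Lipschitz constant at most $C$ along $\partial\Omega$, and
\[
g_\xi^2\leq Cg\big(|\xi|^2+\psi_\xi^2/\psi\big)\quad\mbox{in }\Omega,\mbox{ for all }\xi\in\R^n.
\]
\end{lemma}

\begin{proof}
By Taylor's formula, a function $G\geq0$ on $[-T,T]$ satisfies
\[
|G'(0)|\leq G(0)/T+\big(2G(0)\sup|G''|\big)^{1/2}.
\]
On segments of length $c\psi$ this gives $|Dg|\leq C(\sqrt g+g/\psi)$. As also $|Dg|\leq C$, we get
$|Dg|^2\leq Cg/\psi$. This suffices where $\psi\geq c_0/4$. Where $0\leq\psi<c_0/4$, we use curves in the level sets
of $\psi$ to get $|g_\xi|\leq C\sqrt g\,|\xi|$ for $\xi\perp D\psi$. The component of a general $\xi$ along $D\psi$
has length at most $C|\psi_\xi|$, and the lemma follows.
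\end{proof}

\section{Estimates for tangential second order derivatives}

We call a matrix conformal if it has the form $P+rI$, with $P$ skew-symmetric and $r\in\R$. Given vectors $p\neq0$
and $v$, the conformal matrix $J=|p|^{-2}\big(p\otimes v-v\otimes p+(p\cdot v)I\big)$ satisfies
\begin{equation}\label{conf}
J^Tp=v,\qquad |J|\leq 3|v|/|p| .
\end{equation}

\begin{lemma}\label{moving}
Let $\xi$ be a smooth vector field near $x_1\in\Omega$ whose Jacobian matrix $J=(\partial_j\xi^i)=P+rI$ at $x_1$ is
conformal. Put $B=(u_{ijl}\xi^l)+J^TA+AJ$. Then, at $x_1$,
\[
L\big(D^2u(\xi,\xi)\big)\geq\frac14\|B\|^2-\frac Cg\Big(|\xi|^2+\frac{\psi_\xi^2}{\psi}\Big)
-C|P|^2|FA|+2A(\xi,L\xi).
\]
\end{lemma}

\begin{proof}
In subscripts, $\xi$ stands for the constant vector $\xi(x_1)$. The matrix
$A(t)=e^{tJ^T}D^2u(x_1+t\xi)\,e^{tJ}$ satisfies $\sigma_k(A(t))=e^{2krt}f(x_1+t\xi)$ and $A'(0)=B$. Therefore
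\[
F\cdot B=2kr+(\log f)_\xi,\qquad F\cdot A''(0)=\|B\|^2+(\log f)_{\xi\xi}.
\]
With $T=D^2u_\xi$ we have
\begin{align*}
A''(0)&=D^2u_{\xi\xi}+2(J^TT+TJ)+2J^TAJ+(J^T)^2A+AJ^2,\\
L\big(D^2u(\xi,\xi)\big)&=F\cdot\big(D^2u_{\xi\xi}+2(J^TT+TJ)+2J^TAJ\big)+2A(\xi,L\xi).
\end{align*}
Since $FA$ is symmetric, $\tr(FAJ^2)=kr^2+\tr(FAP^2)$. Thus
\[
L\big(D^2u(\xi,\xi)\big)=\|B\|^2+(\log f)_{\xi\xi}-2kr^2-2\tr(FAP^2)+2A(\xi,L\xi).
\]
By \eqref{Dikin}, $\frac34\|B\|^2\geq\frac3{4k}\big(2kr+(\log f)_\xi\big)^2\geq2kr^2-C\big((\log f)_\xi\big)^2$.
Lemma \ref{glaeser} completes the proof.
\end{proof}

\begin{proposition}\label{weighted}
For all $\xi\in\R^n$ we have
\[
u_{\xi\xi}\leq C\big(|\xi|^2+\psi_\xi^2/\psi\big)\quad\mbox{in }\Omega .
\]
\end{proposition}

\begin{proof}
We shall choose, in this order, a large constant $\Lambda\geq1$ and small constants $\psi_1\leq c_0/2$,
$\delta\leq1$ and $\gamma$. Until they have been chosen, $C$ does not depend on them. Let
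\[
h(t)=\delta+\frac{1-e^{-\Lambda t}}{\Lambda},\qquad m(t)=\int_0^t\frac{dt'}{h(t')} .
\]
For $t\geq0$ we have $\delta\leq h\leq\min\{2,\delta+t\}$ and
$\max\{t/2,\log(1+t/\delta)\}\leq m\leq t/\delta$. Below, $h$, $h'$ and $m$ are evaluated at $\psi(x)$. Put
\[
V(x,\xi)=\tilde h|\xi|^2+\frac{\psi_\xi^2}{m},\qquad \tilde h=h-\gamma|Du|^2 ,
\]
with $\gamma$ so small that $\tilde h\geq h/2$. It suffices to bound
\[
N=\sup\{u_{\xi\xi}(x)/V(x,\xi):x\in\Omega,\ |\xi|=1\}.
\]
If a maximizing sequence tends to $\partial\Omega$, then $\psi_\xi\to0$ along it, and $N\leq C/\delta$ by
Proposition \ref{C1}. So we may assume that $N\geq2/\delta$ is attained at $(x_1,\xi)$, with $x_1\in\Omega$ and
$|\xi|=1$. Then $|A|\geq1$ at $x_1$, and \eqref{big} applies. Variation of $\xi$ gives
\begin{equation}\label{Y}
A\xi=NY,\qquad\mbox{where }\ Y=\tilde h\xi+vD\psi,\quad v=\psi_\xi/m .
\end{equation}

If $\psi(x_1)\leq\psi_1$, use \eqref{conf} to choose a conformal $J_0$ with $J_0^TD\psi=-D^2\psi\,\xi$ at $x_1$.
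Otherwise let $J_0=0$. In both cases $J_0$ and $\zeta=D^2\psi\,\xi+J_0^TD\psi$ are bounded by $C$, and $\zeta=0$ in
the first case. Extend $\xi$ to the affine field
\[
\xi(x)=\xi+J(x-x_1),\qquad J=J_0+\frac{v}{h}\Big|_{x_1} I ,
\]
and let $q(x)=D\psi(x)\cdot\xi(x)$. All the following computations are at $x_1$. Write $E=-L\psi\geq\cF$ and
$G=F(D\psi,D\psi)$. Then
\[
Dq-vDm=\zeta,\qquad Lq=-\frac{2v}{h}E+O(\cF),\qquad Lm=-\frac Eh-\frac{h'}{h^2}G .
\]
Consequently
\begin{align*}
L\Big(\frac{q^2}m\Big)&=2vLq-v^2Lm+\frac2mF(\zeta,\zeta)
\leq-\frac{3v^2}{h}E+\frac{h'v^2}{h^2}G+C\Big(|v|+\frac{|\zeta|^2}m\Big)\cF,\\
L(h|\xi|^2)&=-h'E-\Lambda h'G+4h'F(D\psi,J_0^T\xi)+\frac{4h'v}{h}F(D\psi,\xi)+2h\tr(JFJ^T).
\end{align*}
Fix $\Lambda$ so large that $4F(D\psi,J_0^T\xi)\leq\Lambda G+\cF/2$. Note that $h'\geq c_1:=e^{-\Lambda\max\psi}$ and
\[
2h\tr(JFJ^T)\leq\frac{2v^2}{h}\cF+C\big(|v|+h|J_0|^2\big)\cF .
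\]
Adding, we get
\begin{equation}\label{LV0}
\begin{aligned}
L\Big(h|\xi|^2+\frac{q^2}m\Big)\leq{}&-\Big(\frac{c_1}2+\frac{v^2}h\Big)\cF
+C\Big(|v|+h|J_0|^2+\frac{|\zeta|^2}m\Big)\cF\\
&+\frac{h'}{h^2}\big[v^2G+4vhF(D\psi,\xi)\big].
\end{aligned}
\end{equation}
The coefficient of $\cF$ in the second term is at most $v^2/(2h)+C(\delta+\psi_1)$ if $\psi(x_1)\leq\psi_1$, and at
most $C/\log(1+\psi_1/\delta)$ otherwise. Fix $\psi_1$ and then $\delta$ so that it is at most $v^2/(2h)+c_1/4$ in
both cases. Substituting $vD\psi=Y-\tilde h\xi$ and using $h/2\leq\tilde h\leq h$, we see that the bracket in
\eqref{LV0} equals
\[
F(Y,Y)+(4h-2\tilde h)F(Y,\xi)-\tilde h(4h-\tilde h)F(\xi,\xi)\leq3F(Y,Y).
\]
By \eqref{Y}, $F(Y,Y)\leq N^{-2}\tr(FA^2)$. Next, by \eqref{Lpsi} and \eqref{big},
\begin{align*}
L(|Du|^2|\xi|^2)&\geq2\tr(FA^2)+2Du\cdot D\log f+8F(A\,Du,J^T\xi)\\
&\geq\tr(FA^2)-C(1+v^2/\delta^2)\cF .
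\end{align*}
Fixing $\gamma$ small, we arrive at
\[
L\big(V(x,\xi(x))\big)\leq-c(1+v^2)\cF-\big(\gamma-3\delta^{-2}N^{-2}\big)\tr(FA^2).
\]

On the other hand, $\psi_\xi^2/\psi=v^2m^2/\psi\leq Cv^2$ and $|FA|\leq\cF+\tr(FA^2)$. The skew part of $J$ is
bounded and $L\xi=0$. So Lemma \ref{moving} and \eqref{big} give
\[
L\big(D^2u(\xi,\xi)\big)\geq-C(1+v^2)\cF-C\tr(FA^2).
\]
As $D^2u(\xi(x),\xi(x))-NV(x,\xi(x))$ has a maximum at $x_1$, the last two inequalities imply $N\leq C$.
\end{proof}

\begin{corollary}\label{spectral}
On $\ol\Omega$ we have $|\lambda_i(A)|\leq C$ for $i<n$, and
\begin{equation}\label{FA}
|FA|\leq C\cF .
\end{equation}
\end{corollary}

\begin{proof}
By Proposition \ref{weighted}, $A\leq CI$ on a hyperplane, so $\lambda_{n-1}\leq C$. Since
$\lambda_1+\cdots+\lambda_{n-1}>0$, the first assertion follows. It implies $\sigma_2(A)\leq C\sigma_1(A)$, so
$\cF\geq c$ by \eqref{NM}. Hence $0<F^{nn}\lambda_n=k-\sum_{i<n}F^{ii}\lambda_i\leq C\cF$.
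\end{proof}

\section{The maximum principle for the largest eigenvalue}

A maximum principle for $\Delta u$ is proved in \cite[Section 3]{JW}. In Section 6 we shall need one for the largest
eigenvalue.

\begin{proposition}\label{maxpr}
If $\lambda_n(D^2u)-\psi$ attains its maximum over $\ol\Omega$ at an interior point, then $|D^2u|\leq C$ in $\Omega$.
\end{proposition}

\begin{proof}
We work at the maximum point, in an eigenbasis of $A$, and may assume that $\lambda_n$ is large. Choose the sign of the
last basis vector so that $g_n\geq0$. The function $u_{nn}-\psi$ also has a maximum at this point, so
\[
|u_{nnn}|\leq C,\qquad Lu_{nn}\leq-\cF .
\]
Let $B=D^2u_n$, and let $\mu_1\leq\cdots\leq\mu_k$ be the numbers attached to $B$ in Section 2. Their sum is
$F\cdot B=(k-1)g_n/g\in[0,C/g]$.

We claim that $\mu_1\leq C$. Suppose $\mu_1>0$, and let $Y=B-\mu_1A\in\ol\Gamma_k$. Then $Y_{jj}\geq0$ for some
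$j\leq n-k+1$. By \eqref{LT} and \eqref{FA}, $F^{jj}-F^{nn}\geq c\cF$ when $\lambda_n$ is large. Let $\widetilde F$ be
$F$ with the entries $F^{jj}$ and $F^{nn}$ exchanged. Then $\widetilde F\cdot Y\geq0$ by \eqref{Gar}, so
\[
(F^{jj}-F^{nn})(Y_{jj}-Y_{nn})\leq F\cdot Y\leq F\cdot B\leq C\cF ,
\]
where we used \eqref{big}. Hence $\mu_1\lambda_n-u_{nnn}=-Y_{nn}\leq C$, which proves the claim.

Applying the Cauchy-Schwarz inequality to $\mu_2,\ldots,\mu_k$, we obtain
\[
\|B\|^2\geq\frac{(F\cdot B-C)_+^2}{k-1}\geq(k-1)\frac{g_n^2}{g^2}-\frac Cg .
\]
Therefore $-\cF\geq Lu_{nn}=\|B\|^2+(\log f)_{nn}\geq-C/g$. Now \eqref{gF} bounds $\lambda_n$.
\end{proof}

\section{Estimates for mixed tangential-normal derivatives}

The barrier argument of \cite[Sections 4 and 5]{JW} takes the following form once \eqref{FA} is known.

\begin{lemma}\label{first}
Let $w=Z\cdot Du+\Theta$, where the vector field $Z$ and the function $\Theta$ are bounded by $C$ in
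$C^2(\ol\Omega)$. If $w\leq0$ on $\partial\Omega$, then $w\leq C\psi$ in $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{Lpsi} and \eqref{FA},
\begin{equation}\label{Lw}
|w|\leq C,\qquad |Dw|\leq C(1+|A|),\qquad |Lw|\leq C(\cF+1/g).
\end{equation}
Suppose that $w-N\psi$ has a positive maximum, with $N$ large. At the maximum point $\psi\leq C/N$, so
$|Dw|=N|D\psi|\geq Nc_0/2$ and thus $|A|\geq1$. Then \eqref{big} gives $L(w-N\psi)\geq(N-C)\cF>0$, a contradiction.
\end{proof}

Taking $w=\pm(\psi_i\partial_j-\psi_j\partial_i)(u-\varphi)$ and recalling Proposition \ref{C1}, we obtain
\begin{equation}\label{mixed}
|D^2u\,\tau|\leq C\quad\mbox{on }\partial\Omega,\mbox{ for all unit tangent vectors }\tau .
\end{equation}

\section{An inequality near the boundary}

We begin with two algebraic inequalities.

\begin{lemma}\label{alg}
Let $A\in\Gamma_k$ have eigenvalues $\lambda_1\leq\cdots\leq\lambda_n$, and let $a_1\geq\cdots\geq a_n$ be the
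eigenvalues of $F/\cF$. Then
\begin{equation}\label{alg1}
a_n\lambda_n\leq\frac1\cF+Ca_n\lambda^-(A)+C\frac{\lambda^-(A)^2}{\lambda_n}.
\end{equation}
If moreover $\sa$ is a symmetric matrix with eigenvalues $a_1,\ldots,a_n$ and $\sa e_n=a_ne_n$, then
\begin{equation}\label{alg2}
\lambda^-(X)^2+\sa(Xe_n,Xe_n)\leq CR\,(\sa\cdot X+Ra_n)
\end{equation}
for all $X\in\Gamma_k$ with $|X|\leq R$. Here $C$ depends only on $n$ and $k$.
\end{lemma}

\begin{proof}
Let $\lambda'=(\lambda|n)\in\Gamma_{k-1}$. We first show that
\begin{equation}\label{sk}
-\sigma_k(\lambda')\leq C\lambda^-(A)\,\sigma_{k-1}(\lambda')+C\lambda^-(A)^2\sigma_{k-2}(\lambda').
\end{equation}
We may assume $\sigma_k(\lambda')<0$, so that $k<n$. By Rolle's theorem, the derivative of order $n-1-k$ of
$\prod_{i<n}(t+\lambda_i)$ is a multiple of $\prod_{j\leq k}(t+r_j)$ with real $r_j\geq\lambda_1$. For $i\leq k$,
$\sigma_i(r)$ is a fixed positive multiple of $\sigma_i(\lambda')$. Thus $r\in\Gamma_{k-1}\subset\R^k$, and some $r_j$
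lies in $[-\lambda^-(A),0)$. We have
\[
\sigma_k(r)=r_j\sigma_{k-1}(r)-r_j^2\sigma_{k-2}(r|j),
\]
and the numbers $\sigma_{k-2}(r|i)$ are positive with sum $2\sigma_{k-2}(r)$. This proves \eqref{sk}. To obtain
\eqref{alg1}, divide the identity $\lambda_n\sigma_{k-1}(\lambda')=\sigma_k(\lambda)-\sigma_k(\lambda')$ by
$\cF\sigma_k(\lambda)$, and use \eqref{sk} together with
$\cF\sigma_k(\lambda)\geq\sigma_{k-1}(\lambda)\geq\lambda_n\sigma_{k-2}(\lambda')$.

For \eqref{alg2}, note that $\sa\cdot X\geq0$ by \eqref{Gar}. We may assume that $\sa$ is diagonal. Fix $\alpha<n$ and
rotate $\sa$ by an angle $\theta$ in the plane of $e_\alpha$ and $e_n$. By \eqref{Gar},
\[
0\leq\sa\cdot X+(a_\alpha-a_n)\big(2X_{\alpha n}\sin\theta\cos\theta+(X_{nn}-X_{\alpha\alpha})\sin^2\theta\big).
\]
The choice $\tan\theta=-X_{\alpha n}/(2R)$ gives $(a_\alpha-a_n)X_{\alpha n}^2\leq3R\,\sa\cdot X$. This bounds the
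second term in \eqref{alg2}.

For the first term, let $\mu_1\leq\cdots\leq\mu_n$ now denote the eigenvalues of $X$, and suppose $\mu_1<0$. Put
$\mu''=(\mu_2,\ldots,\mu_{n-1})$. Then $\sigma_{k-2}(\mu'')>0$, and with
$m=\sigma_{k-1}(\mu'')/\sigma_{k-2}(\mu'')$ we have
\[
\sigma_k(p,\mu'',q)=\sigma_{k-2}(\mu'')\big[(p+m)(q+m)-d\big],\qquad
d=m^2-\frac{\sigma_k(\mu'')}{\sigma_{k-2}(\mu'')}\geq\frac{m^2}k ,
\]
the last step being Newton's inequality. Since $\sigma_{k-1}(\mu|n)>0$, we have $m>-\mu_1>0$. So
$\mu''\in\Gamma_{k-1}$, and $m\leq C\sigma_1(\mu'')\leq CR$ by the Newton-Maclaurin inequalities. From
$\sigma_k(\mu)>0$ we get
\[
\mu_1+m\geq\frac{m^2}{k(\mu_n+m)}\geq c\,\frac{\mu_1^2}R .
\]
Starting from $(p,q)=(\mu_1,\mu_n)$, move along the hyperbola on which $(p+m)(q+m)$ is constant until $p+m$ is halved
and $q+m$ is doubled. As $\sigma_k$ stays constant, we remain in $\Gamma_k$. Hence, by \eqref{Gar},
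\[
0\leq\sum_ia_i\mu_i-\frac{a_1}2(\mu_1+m)+a_n(\mu_n+m).
\]
Finally $a_1\geq1/n$, and $\sum a_i\mu_i\leq\sa\cdot X$ because the two sequences are oppositely ordered. This proves
\eqref{alg2}.
\end{proof}

By Proposition \ref{maxpr}, we may assume from now on that $\lambda_n(D^2u)-\psi$ attains its maximum $M$ at a boundary
point, which we take as the origin. Our aim is to show that $M\leq C$. Throughout this section and the next we
therefore suppose that $M$ is larger than a suitable constant $C$. Note that $|D^2u|\leq 2M$ in $\Omega$.

Subtracting a linear function from $u$ and $\varphi$, we may assume $Du(0)=0$. Choose coordinates $x=(x',x_n)$ so that
$\Omega$ is given near $0$ by
\[
s(x):=x_n-\omega(x')>0,\qquad\omega(0)=0,\quad D\omega(0)=0 .
\]
We identify $\R^{n-1}$ with $\{x_n=0\}$, and Greek indices run from $1$ to $n-1$. For $\eta\in\R^{n-1}$ let
$\hat\eta=(\eta,D\omega(x')\cdot\eta)$. These are the vectors orthogonal to $Ds(x)$. With
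$\phi(x')=\varphi(x',\omega(x'))$, define two quadratic forms on $\R^{n-1}$ by
\[
b(x)=D^2\phi(x')-u_n(x)D^2\omega(x'),\qquad
Q(x)(\eta,\eta)=D^2u(x)(\hat\eta,\hat\eta)-b(x)(\eta,\eta).
\]
The boundary condition gives $Q=0$ on $\partial\Omega$. Near $0$ we have $cs\leq\psi\leq Cs$ and
$|\psi_{\hat\eta}|\leq C\psi|\eta|$ in $\Omega$. Since $0\leq D^2u+CI\leq CMI$ by Corollary \ref{spectral},
Proposition \ref{weighted} yields
\begin{equation}\label{Q}
|Q|\leq C,\qquad|D^2u\,\hat\eta|\leq C\sqrt M\,|\eta| .
\end{equation}
We shall use the barrier
\[
\rho=\psi+\tfrac14|x|^2,\qquad\mbox{which satisfies}\quad L\rho\leq-\cF/2,\quad |x_n|+|x|^2\leq C\rho .
\]
By \eqref{mixed}, $|u_n|\leq C|x|$ on $\partial\Omega$. So $|u_n|\leq C|x|+C\min\{1,Ms\}$ in $\Omega$ near $0$, and
\begin{equation}\label{un}
u_n^2\leq CM\rho .
\end{equation}

Let $\zeta_1,\ldots,\zeta_{n-1},e$ be an orthonormal eigenbasis of $D^2u(0)$, with eigenvalues
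$\lambda_1\leq\cdots\leq\lambda_{n-1}\leq\lambda_n=M$ and with $e\cdot e_n\geq0$. Let $a_1\geq\cdots\geq a_n$ be the
corresponding eigenvalues of $F(0)/\cF(0)$. These numbers are fixed from now on. By \eqref{mixed} and \eqref{FA},
$|e-e_n|\leq C/M$ and $a_n\leq C/M$. Write
\[
\zeta_\alpha=\tau_\alpha+t_\alpha e,\qquad\tau_\alpha\in\R^{n-1},\quad|t_\alpha|\leq C/M .
\]
Then
\begin{equation}\label{tau}
\tau_\alpha\cdot\tau_\beta=\delta_{\alpha\beta}+t_\alpha t_\beta,\qquad
b(0)(\tau_\alpha,\tau_\alpha)=\lambda_\alpha+Mt_\alpha^2 .
\end{equation}
Define
\[
\sA=\sum_\alpha a_\alpha\tau_\alpha\otimes\tau_\alpha,\qquad
\ell(x)=\sA\cdot b(x)=\ell_0(x')-H(x')u_n(x),
\]
where $\ell_0=\sA\cdot D^2\phi$ and $H=\sA\cdot D^2\omega$ are bounded by $C$ in $C^2$. Since
$\sA=F(0)/\cF(0)+O(1/M)$, \eqref{Lpsi} gives $\psi_n(0)H(0)=-\sA\cdot D^2\psi(0)\geq1/2$. We fix $r_0\geq c$ so small
that everything above holds in $\ol\Omega\cap\ol B_{2r_0}$, and that in this set
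\[
H\geq c,\qquad\rho_n\geq c,\qquad r_0^2|Q|\leq1/2 .
\]

\begin{proposition}\label{pos}
There is a number $\cE\geq0$ such that
\begin{equation}\label{pos1}
\ell\geq\cE-C\rho\quad\mbox{in }\Omega\cap B_{r_0},\qquad\quad
\sum_\beta a_\beta\big(\tau_\beta\cdot D\ell_0(0)\big)^2\leq C\cE .
\end{equation}
If $k=2$, then in addition
\begin{equation}\label{pos2}
\big|\sA-\tfrac1{n-1}I_{n-1}\big|^2\leq C\cE .
\end{equation}
\end{proposition}

\begin{proof}
Let $\cE$ be the minimum of $\ell+C_1|x|^2$ on $\partial\Omega\cap\ol B_{2r_0}$, attained at $\bar x$. Since $\ell$ is
bounded, $\bar x\in B_{r_0}$ if $C_1$ is large. By polar decomposition there is an orthogonal matrix $U$ that maps
$\R^{n-1}$ onto the tangent space at $\bar x$ and $e_n$ to the inner normal, with
$|U\eta-\hat\eta|\leq C|\bar x|^2|\eta|$. Let $X=U^TD^2u(\bar x)U\in\Gamma_k$, and let $X'$ be its upper left block of
size $n-1$. By Proposition \ref{C1}, $|X'-b(\bar x)|\leq C|\bar x|^2$, with $C$ independent of $C_1$. We can thus fix
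$C_1$ so that
\begin{equation}\label{E}
\cE\geq\sA\cdot X'+|\bar x|^2 .
\end{equation}
Note also that $|X'-b(0)|\leq C|\bar x|$, because $|u_n(\bar x)|\leq C|\bar x|$.

Apply Lemma \ref{first} to $\cE-\ell-C_1|x|^2$, multiplied by a cut-off function that is supported in $B_{2r_0}$ and
equals $1$ on $B_{r_0}$. This gives
\[
\cE-\ell-C_1|x|^2\leq C\psi\quad\mbox{in }\Omega\cap B_{r_0},
\]
and hence the first inequality in \eqref{pos1}. Both sides vanish at $\bar x$, so differentiation in $x_n$ gives
$Hu_{nn}(\bar x)\leq C$. With \eqref{mixed} and Corollary \ref{spectral} we conclude that $|X|\leq C$.

By \eqref{tau}, $\sA$ has the same eigenvalues as the Gram matrix
\[
\big(\sqrt{a_\alpha a_\beta}\,\tau_\alpha\cdot\tau_\beta\big)
=\big(a_\alpha\delta_{\alpha\beta}+\sqrt{a_\alpha a_\beta}\,t_\alpha t_\beta\big).
\]
So we can write $\sA=\sA'+z\otimes z$, where $\sA'$ has eigenvalues $a_1,\ldots,a_{n-1}$, $z\in\R^{n-1}$, and
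$|z|^2=y:=\sum a_\alpha t_\alpha^2$. Let $\sa=\sA'+a_ne_n\otimes e_n$ and
\[
S=\sa\cdot X+\big(X+\lambda^-(X)I\big)(z,z)+|\bar x|^2\leq C .
\]
All three terms of $S$ are nonnegative, and
\begin{equation}\label{S}
\sA\cdot X'+|\bar x|^2=S-a_nX_{nn}-\lambda^-(X)\,y .
\end{equation}
We shall show that the last two terms are $O(S/M)$. By \eqref{alg2},
\begin{equation}\label{s1}
\lambda^-(X)^2\leq C(S+a_n).
\end{equation}
Next let $\gamma_0=k/\cF(0)=\sum_{i\leq n}a_i\lambda_i$. We claim that
\begin{equation}\label{s2}
\gamma_0\leq CS .
\end{equation}
If $g(\bar x)\geq g(0)/4$, then $\sa\cdot X\geq\gamma_0/4$ by \eqref{Gar}. Otherwise $g(0)\leq C|\bar x|^2$ by Lemma
\ref{glaeser}, while $\gamma_0\leq Cg(0)$ by \eqref{big}. So \eqref{s2} holds in both cases.

By \eqref{tau} and \eqref{S},
\[
\gamma_0-Ma_n+My=\sA\cdot b(0)\leq\sA\cdot X'+C|\bar x|\leq C\sqrt S+Ca_n .
\]
Therefore
\begin{equation}\label{s3}
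My\leq C\sqrt S+2Ma_n .
\end{equation}
Using \eqref{tau} again, and $a_1\geq1/n$, we find
\[
-\lambda_1=Mt_1^2-b(0)(\tau_1,\tau_1)\leq nMy+C\lambda^-(X)+C|\bar x| .
\]
With \eqref{s1} and \eqref{s3} this gives $\lambda^-(D^2u(0))^2\leq C(S+a_n+M^2a_n^2)$. We insert this bound and
\eqref{s2} into \eqref{alg1}. The middle term on the right of \eqref{alg1} is at most $Ca_n$ by Corollary
\ref{spectral}, and can be absorbed. We obtain
\[
a_n\leq\frac{CS}M+\frac{Ca_n}{M^2}+Ca_n^2 .
\]
Since $a_n\leq C/M$ and $M$ is large, it follows from this, \eqref{s1} and \eqref{s3} that
\begin{equation}\label{s4}
a_n\leq CS/M,\qquad y\leq C\sqrt S/M,\qquad\lambda^-(X)\leq C\sqrt S .
\end{equation}
Now \eqref{E} and \eqref{S} give $\cE\geq S-CS/M\geq S/2\geq0$.

At $\bar x$, the derivative of $\ell_0-Hu_n+C_1|x|^2$ along $\hat\tau_\beta$ vanishes. Hence
\[
|\tau_\beta\cdot D\ell_0(0)|\leq C|X(\tau_\beta,e_n)|+C|\bar x| .
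\]
Moreover,
\[
\sum_\beta a_\beta X(\tau_\beta,e_n)^2\leq\sa(Xe_n,Xe_n)+X(z,e_n)^2\leq CS .
\]
Here the first term is bounded by \eqref{alg2} and \eqref{s4}. The second is bounded by the Cauchy-Schwarz inequality
for the nonnegative form $X+\lambda^-(X)I$, since $z\perp e_n$. This completes the proof of \eqref{pos1}.

If $k=2$, then $1-(n-1)a_i=\lambda_i/\sigma_1(\lambda)$, and the squares of these $n$ numbers have sum less than $1$. So
\[
\sum_\alpha\big(1-(n-1)a_\alpha\big)^2\leq1-\big(1-(n-1)a_n\big)^2\leq2(n-1)a_n ,
\]
and \eqref{pos2} follows from \eqref{s4}.
\end{proof}

\section{Estimates for double normal derivatives}

We keep the notation of Section 6, and put
\[
K=M^{3/4},\qquad v_\alpha=D^2\omega(0)\tau_\alpha,\qquad\eta^0_\alpha(x)=\tau_\alpha-x_nv_\alpha\in\R^{n-1}.
\]

\begin{proposition}\label{key}
If $M$ is sufficiently large, then
\[
\sum_\alpha a_\alpha Q(x)\big(\eta^0_\alpha(x),\eta^0_\alpha(x)\big)\leq K\rho(x)\quad\mbox{in }\Omega\cap B_{r_0}.
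\]
\end{proposition}

We first show that this finishes the a priori estimate.

\begin{proposition}\label{apriori}
We have $|D^2u|\leq C$ in $\Omega$.
\end{proposition}

\begin{proof}
Suppose that $M$ is large. The function $u_{ee}-\psi$ attains its maximum over $\ol\Omega$ at $0$, and $e$ points into
$\Omega$. So $u_{ee\tau_\alpha}(0)=0$ and $u_{eee}(0)\leq C$. Differentiating the equation in the direction $e$ and using
\eqref{big}, we get at $0$
\[
-C\leq\frac{(\log f)_e}{\cF}=\sum_\alpha a_\alpha u_{\zeta_\alpha\zeta_\alpha e}+a_nu_{eee}
=\sum_\alpha a_\alpha u_{\tau_\alpha\tau_\alpha e}+\Big(a_n+\sum_\alpha a_\alpha t_\alpha^2\Big)u_{eee}.
\]
Thus $\sum a_\alpha u_{\tau_\alpha\tau_\alpha e}(0)\geq-C$. Both sides of the inequality in Proposition \ref{key} vanish at
$0$, and $Q(0)=0$. Differentiating that inequality along $e$ and using \eqref{mixed}, we obtain
\[
\sum_\alpha a_\alpha u_{\tau_\alpha\tau_\alpha e}(0)+H(0)\,D^2u(0)(e,e_n)\leq CK .
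\]
Since $D^2u(0)(e,e_n)=M\,e\cdot e_n\geq M/2$, this gives $M\leq CM^{3/4}$. Hence $M\leq C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\textbf{Step 1. The test function.} For $x\in\ol\Omega\cap\ol B_{r_0}$, $x\neq0$, define
\[
\Phi(x)=\max_{\eta_1,\ldots,\eta_{n-1}\in\R^{n-1}}\sum_\alpha a_\alpha
\Big(Q(x)(\eta_\alpha,\eta_\alpha)-\frac{|\eta_\alpha-\eta^0_\alpha(x)|^2}{|x|^2}\Big)-K\rho(x).
\]
It suffices to prove $\Phi\leq0$. Since $|x|^2|Q|\leq1/2$, the maximum is attained at
$\eta_\alpha=(I-|x|^2Q)^{-1}\eta^0_\alpha$, and
\begin{equation}\label{eta}
|\eta_\alpha-\eta^0_\alpha(x)|\leq C|x|^2,\qquad\Phi=\sum_\alpha a_\alpha Q(\eta_\alpha,\eta^0_\alpha)-K\rho .
\end{equation}
So $\Phi$ extends continuously to $0$. It is nonpositive on $\partial\Omega$, and also on $\partial B_{r_0}$ because $K$ is
large. Suppose that $\Phi$ has a positive maximum at $x_1\in\Omega\cap B_{r_0}$, and let $\eta_\alpha$ be the maximizing
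vectors at $x_1$.

We extend the vectors $\hat\eta_\alpha$ to fields to which Lemma \ref{moving} applies. The skew matrix
$J^0_\alpha=e_n\otimes v_\alpha-v_\alpha\otimes e_n$ satisfies $(J^0_\alpha)^TDs(0)=-D^2s(0)\tau_\alpha$, and its first
$n-1$ rows form the Jacobian matrix of $\eta^0_\alpha$. By \eqref{conf} we can correct it to a conformal matrix $J_\alpha$ with
\begin{equation}\label{J}
J_\alpha^TDs(x_1)=-D^2s(x_1)\hat\eta_\alpha,\qquad|J_\alpha-J^0_\alpha|\leq C|x_1| .
\end{equation}
Let $\eta_\alpha(x)$ be the affine map with value $\eta_\alpha$ at $x_1$ whose Jacobian matrix consists of the first $n-1$ rows
of $J_\alpha$. Put
\[
\xi_\alpha(x)=\big(\eta_\alpha(x),D\omega(x')\cdot\eta_\alpha(x)\big).
\]
Differentiating $\xi_\alpha\cdot Ds=0$, comparing with \eqref{J} and using $s_n=1$, we see that the Jacobian matrix of
$\xi_\alpha$ at $x_1$ is $J_\alpha$. Define, near $x_1$,
\[
W=\sum_\alpha a_\alpha D^2u(\xi_\alpha,\xi_\alpha),\quad
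\tilde\ell=\sum_\alpha a_\alpha b(\eta_\alpha,\eta_\alpha),\quad
\Pi=\sum_\alpha a_\alpha\frac{|\eta_\alpha-\eta^0_\alpha|^2}{|x|^2}.
\]
Then $W-\tilde\ell-\Pi-K\rho$ has a positive local maximum at $x_1$. From now on everything is evaluated at $x_1$. By
\eqref{eta} and \eqref{J}, $|D\Pi|\leq C|x_1|$ and $|D^2\Pi|\leq C$. The function $\tilde\ell$ satisfies the bounds \eqref{Lw}.

\textbf{Step 2. The conditions at the maximum point.} Let
\[
B_\alpha=(u_{ijl}\xi^l_\alpha)+J_\alpha^TA+AJ_\alpha .
\]
We have $\psi_{\xi_\alpha}^2/\psi\leq C$, and $|A(\xi_\alpha,L\xi_\alpha)|\leq C\sqrt M\cF$ by \eqref{Q}. Lemma \ref{moving},
\eqref{FA} and \eqref{Lw} therefore give
\[
0\geq L(W-\tilde\ell-\Pi-K\rho)\geq\frac14\sum_\alpha a_\alpha\|B_\alpha\|^2+\Big(\frac K2-C\sqrt M\Big)\cF-\frac Cg .
\]
As $K=M^{3/4}$, it follows that $g\cF\leq C/K$. By \eqref{gF}, $\sigma_2(A)\leq Cg$ and
\begin{equation}\label{small}
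|A|\leq\sigma_1(A)\leq1,\qquad\sum_\alpha a_\alpha\|B_\alpha\|^2\leq\frac C{\sigma_2(A)} .
\end{equation}

Since $|\eta_\alpha-\tau_\alpha|\leq C\rho$, we have $|\tilde\ell-\ell|\leq C\rho$. Also $W>\tilde\ell+K\rho$. So Proposition
\ref{pos} gives
\begin{equation}\label{Wlow}
W\geq\cE+K\rho/2>0 .
\end{equation}

Next we use $DW=D\tilde\ell+D\Pi+KD\rho$. Since $|A|\leq1$ and $\rho_n\geq c$, it implies $|DW|\geq cK$. The derivatives
along the vectors $\xi_\beta$ are much smaller. Indeed, $\xi_\beta\cdot D\rho=O(|x_1|)$. The derivative of $\eta_\alpha$ along
$\xi_\beta$ is also $O(|x_1|)$, by \eqref{J} and because $\xi_\beta\cdot e_n=O(|x_1|)$. Differentiating
$\tilde\ell=\sum a_\alpha(D^2\phi-u_nD^2\omega)(\eta_\alpha,\eta_\alpha)$, we therefore find
\[
\xi_\beta\cdot DW=\tau_\beta\cdot D\ell_0(0)+O\big(K|x_1|+|u_n|+|A\xi_\beta|\big).
\]
By \eqref{un} and \eqref{Wlow}, $K^2|x_1|^2+u_n^2\leq CK^2\rho\leq CKW$. Put $\Sigma=\sum a_\beta|A\xi_\beta|^2$. Then
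\eqref{pos1} and \eqref{Wlow} give
\begin{equation}\label{tang}
\sum_\beta a_\beta(\xi_\beta\cdot DW)^2\leq C(KW+\Sigma).
\end{equation}
The vector $w=\sum a_\alpha B_\alpha\xi_\alpha$ satisfies
\[
w-DW=\sum_\alpha a_\alpha\big(AJ_\alpha\xi_\alpha-J_\alpha^TA\xi_\alpha\big).
\]
This difference is bounded, and its product with $\xi_\beta$ is $O(|A\xi_\beta|+\sqrt\Sigma)$. Hence
\begin{equation}\label{w}
|w|\geq cK,\qquad\sum_\beta a_\beta(w\cdot\xi_\beta)^2\leq C(KW+\Sigma).
\end{equation}
It remains to show that these inequalities are incompatible with \eqref{small} when $K$ is large.

\textbf{Step 3. The case $k\geq3$.} Let $\bar\lambda\leq1$ be the largest eigenvalue of $A$, let $\bar e$ be a corresponding unit
eigenvector, and let $\varepsilon>0$ be the trace of $A$ on $\bar e^\perp$. If $X\in\ol\Gamma_3$, then
$(\lambda(X)|n)\in\ol\Gamma_2$, so
\begin{equation}\label{G3}
|\lambda_i(X)|\leq\sum_{j<n}\lambda_j(X)\leq\tr\big(X|_{\bar e^\perp}\big)\quad\mbox{for } i<n .
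\end{equation}
In particular the other eigenvalues of $A$ lie in $[-\varepsilon,\varepsilon]$. We also have $\varepsilon\leq C\bar\lambda$ and
$\sigma_2(A)\geq\bar\lambda\varepsilon$.

By \eqref{Dikin}, the two matrices $\|B_\alpha\|A\pm B_\alpha$ belong to $\ol\Gamma_3$. Their traces on $\bar e^\perp$ are
nonnegative and add up to $2\varepsilon\|B_\alpha\|$. So \eqref{G3} gives
\[
\pm B_\alpha\leq\|B_\alpha\|\,\bar A,\qquad\bar A:=A+2\varepsilon I>0 .
\]
Consequently $B_\alpha(\xi,\zeta)^2\leq\|B_\alpha\|^2\bar A(\xi,\xi)\bar A(\zeta,\zeta)$ for all $\xi,\zeta$. Define $\theta\geq0$ by
$\theta^2=\sum a_\alpha(\xi_\alpha\cdot\bar e)^2\leq C$. Then
$\sum a_\alpha\bar A(\xi_\alpha,\xi_\alpha)\leq\bar\lambda\theta^2+C\varepsilon$, and the Cauchy-Schwarz inequality and \eqref{small}
yield
\begin{equation}\label{wz}
(w\cdot\zeta)^2\leq C\,\frac{\bar\lambda\theta^2+\varepsilon}{\bar\lambda\varepsilon}\,\bar A(\zeta,\zeta)\quad\mbox{for all }\zeta\in\R^n .
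\end{equation}
Since $|\bar A|\leq C\bar\lambda$ and $|w|\geq cK$, we get $K^2\leq C(1+\bar\lambda\theta^2/\varepsilon)$. For large $K$ this forces
$0<\varepsilon\leq\bar\lambda\theta^2$. It follows that
\[
W\leq\bar\lambda\theta^2+C\varepsilon\leq C\theta^2,\qquad\Sigma\leq\bar\lambda^2\theta^2+C\varepsilon^2\leq C\theta^2 .
\]
On $\bar e^\perp$ we have $\bar A\leq3\varepsilon I$. So by \eqref{wz} the component of $w$ in $\bar e^\perp$ has length at most
$C\theta$, and therefore $|w\cdot\bar e|\geq cK$. Now \eqref{w} gives
\[
(cK^2-C)\theta^2\leq\sum_\beta a_\beta(w\cdot\xi_\beta)^2\leq CK\theta^2 ,
\]
which is impossible for large $K$.

\textbf{Step 4. The case $k=2$.} Here $a_\alpha\geq c$ for all $\alpha<n$, by \eqref{LT}. Let $\cP$ be the orthogonal projection onto
$Ds(x_1)^\perp$, and write
\[
\sum_\alpha a_\alpha\xi_\alpha\otimes\xi_\alpha=\frac{\cP}{n-1}+\sD,\qquad\sD=\cP\sD\cP .
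\]
By \eqref{pos2} and \eqref{Wlow}, $|\sD|\leq C(\sqrt\cE+|x_1|)\leq C\sqrt W$. Every symmetric matrix $Y$ satisfies
$\sigma_1(Y)^2-2\sigma_2(Y)=\tr Y^2\geq|Y\cP|^2+(\sigma_1(Y)-\cP\cdot Y)^2$, and hence
\begin{equation}\label{YP}
|Y\cP|^2\leq2(\cP\cdot Y)\,\sigma_1(Y)-2\sigma_2(Y).
\end{equation}
Let $T=\cP\cdot A>0$. Then $|A\cP|^2\leq2T$ by \eqref{YP} and \eqref{small}. So
$T/(n-1)=W-\sD\cdot A\leq W+C\sqrt{WT}$, which gives $T\leq CW$. Thus
\[
|A\cP|\leq C\sqrt W,\qquad\Sigma\leq CW .
\]
Write $B_\beta=p_\beta A+Y_\beta$, where $p_\beta\in\R$ and $\cP\cdot Y_\beta=0$. By \eqref{Dikin}, $|p_\beta|\leq\|B_\beta\|$. Since
$\|A\|=\sqrt2$, we get $\|Y_\beta\|\leq3\|B_\beta\|$. For $k=2$ the definition of $\|\cdot\|$ shows that
$-2\sigma_2(Y)\leq\sigma_2(A)\|Y\|^2$. So \eqref{YP} and \eqref{small} give $|Y_\beta\cP|\leq C$. By the symmetry of third derivatives,
\[
p_\beta W+\sD\cdot Y_\beta=\sum_\alpha a_\alpha B_\beta(\xi_\alpha,\xi_\alpha)=\xi_\beta\cdot DW+O(\sqrt\Sigma).
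\]
With \eqref{tang} this yields $|p_\beta|\leq C\sqrt{K/W}$. Hence
\[
|B_\beta\xi_\beta|\leq C|p_\beta|\,|A\cP|+C|Y_\beta\cP|\leq C\sqrt K .
\]
So $|w|\leq C\sqrt K$, which contradicts \eqref{w} for large $K$. The proof is complete.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{second}}

Let $\Omega$, $\varphi$ and $f$ be as in either theorem, and put $g=f^{1/(k-1)}$. Extend $\varphi$ to $\R^n$ with the same regularity.
As in \cite{CNS}, $\Omega$ has a defining function $\psi$, as regular as $\partial\Omega$, which satisfies \eqref{psi}. To see this, let
$d$ be the signed distance to $\partial\Omega$, positive inside. Near $\partial\Omega$, the Hessian of $Rd^2/2-d$ lies in $\Gamma_k$. Take
a regularized minimum of $d-Rd^2/2$ and $\epsilon_1-\epsilon_2|x|^2$, where $0<\epsilon_2\ll\epsilon_1\ll1$, multiply it by a large
constant, and extend it as a negative function outside $\ol\Omega$.

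Let $\chi_\epsilon$ be a standard mollifier supported in $B_\epsilon$, and set
\[
\psi_\epsilon=\psi*\chi_\epsilon-3\epsilon\sup|D\psi|,\quad\Omega_\epsilon=\{\psi_\epsilon>0\},\quad
\varphi_\epsilon=\varphi*\chi_\epsilon,\quad g_\epsilon=g*\chi_\epsilon+\epsilon .
\]
Points of $\ol\Omega_\epsilon$ lie in $\Omega$, at distance more than $\epsilon$ from $\partial\Omega$. So $g_\epsilon$ is smooth and
positive on $\ol\Omega_\epsilon$. Since $\ol\Gamma_k$ is convex, $\psi_\epsilon$ satisfies \eqref{psi} for small $\epsilon$, with $c_0/2$
in place of $c_0$. In particular $\Omega_\epsilon$ is smooth and uniformly $(k-1)$-convex. By the existence theorem of \cite{CNS} quoted
in the introduction, there is a $k$-convex $u_\epsilon\in C^\infty(\ol\Omega_\epsilon)$ with
$\sigma_k(D^2u_\epsilon)=g_\epsilon^{k-1}$ in $\Omega_\epsilon$ and $u_\epsilon=\varphi_\epsilon$ on $\partial\Omega_\epsilon$.

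Under the hypotheses of Theorem \ref{second}, Propositions \ref{C1} and \ref{weighted} and Corollary \ref{spectral} apply to $u_\epsilon$
with constants independent of $\epsilon$. A subsequence therefore converges, in $C^1_{\rm loc}(\Omega)$ and weakly$^*$ in
$W^{2,\infty}_{\rm loc}(\Omega)$, to a Lipschitz function $u$ with $|u-\varphi|\leq C\psi$. The convexity of $\ol\Gamma_k$ and the weak
continuity of the minors of the Hessian show that $u$ is a $k$-convex solution of \eqref{eq}. The inequality of Proposition
\ref{weighted} passes to the limit, and gives the eigenvalue bounds of Theorem \ref{second} as in Corollary \ref{spectral}. Under the
hypotheses of Theorem \ref{main}, Proposition \ref{apriori} also gives $|D^2u_\epsilon|\leq C$ in $\Omega_\epsilon$, uniformly in
$\epsilon$. Hence $|u|_{C^{1,1}(\ol\Omega)}\leq C$.

Finally, let $u$ and $\tilde u$ be two $k$-convex solutions, and suppose that $\tilde u>u$ somewhere. For small $\epsilon>0$ the function
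$\tilde u+\epsilon|x|^2-u$ has an interior maximum. By Bony's maximum principle \cite{Bo}, $D^2u\geq D^2\tilde u+\epsilon I$ on a set of
positive measure. Almost everywhere on this set $f=\sigma_k(D^2u)\geq\sigma_k(D^2\tilde u)+\epsilon^k>f$, which is absurd. This proves
uniqueness, and with it both theorems. \qed

\end{document}
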